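# The asymptotic genus of an ergodic flow is half its absolute helicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a $C^1$ vector field on a closed oriented 3-manifold, and let $\mu$ be an ergodic measure not carried by a single orbit. We prove that null-homologous knots formed by orbit arcs of duration $T$ that equidistribute to $\mu$ have Seifert genus $\frac12|\mathrm{Hel}(\mu)|T^2+o(T^2)$. This solves the asymptotic genus problem. Dehornoy and Rechtman proved the formula for right-handed flows and expected it to fail in general. We also compute, to leading order, the whole Thurston norm of a link of long orbits. Finally, we show that the genus can fail to converge when $\mu$ is not ergodic.

## 1. Introduction

Let $X$ be a vector field with flow $\phi^t$ on a closed connected oriented 3-manifold $M$. Following an orbit for time $T$ and closing it up gives a knot. Arnold [A] and Vogel [V] showed that the linking numbers of such knots recover the helicity. Does the Seifert genus $g$, divided by $T^2$, also converge? This is [De, Question 5.4], and it is the open problem that motivates [DR].

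The best previous results known to me are the following.

* Baader [Ba], building on Gambaudo and Ghys [GG], determined the asymptotic *slice* genus of smooth ergodic volume-preserving fields with Morse zeros on domains of $\mathbb R^3$. In that setting it gives $\liminf g/T^2\ge\frac12|\mathrm{Hel}|$.
* Dehornoy and Rechtman [DR] proved $g/T^2\to\frac12|\mathrm{Hel}|$ for equidistributing periodic orbits of nonsingular right-handed or left-handed flows on rational homology spheres. These orbits bound Birkhoff sections. For general flows, they expected the limit "to be strictly larger than half the absolute value of the helicity".

### Results

Throughout, $X$ is $C^1$ and may have arbitrary zeros. A finite invariant measure is *diffuse* if each single orbit has measure zero. Invariant volumes are diffuse, and so is every ergodic measure not carried by a zero or a periodic orbit.

We write $\mathrm{Lk}(\mu,\nu)$ for Arnold's linking number of invariant measures (§2), and $\mathrm{Hel}(\mu)=\mathrm{Lk}(\mu,\mu)$. If $\mu$ is a volume form and $i_X\mu=d\alpha$, this is the usual helicity $\int\alpha\wedge d\alpha$. We write $\nu_p$ for the limit of the time averages along the orbit of $p$. It exists and is ergodic almost everywhere, for every invariant measure.

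As in Arnold's theorem, the closing arcs must be negligible. We call such closings *admissible* (Definition 2.3). Periodic orbits need no closing. Lemma 2.5 treats broken lines, arcs transverse to $X$, and shortest geodesics.

**Theorem A.** *Let $\mu$ be a diffuse ergodic probability measure. Let $K_n$ be null-homologous knots that are periodic orbits, or admissibly closed orbit arcs, of durations $T_n\to\infty$. If their time averages converge to $\mu$, then*
$$\lim_{n\to\infty}\frac{g(K_n)}{T_n^2}=\frac12\,|\mathrm{Hel}(\mu)|.$$
*In particular, for any invariant measure of a flow on a rational homology sphere, almost every point $p$ that is neither fixed nor periodic has asymptotic genus $\frac12|\mathrm{Hel}(\nu_p)|$.*

Now let $L=K_1\cup\dots\cup K_m$ be an oriented link with exterior $E$, whose components vanish in $H_1(M;\mathbb R)$. For $a\in\mathbb R^m$, let $x_L(a)$ be the infimum of the Thurston norm [Th] over the classes in $H_2(E,\partial E;\mathbb R)\cong H_2(M,L;\mathbb R)$ with boundary $\sum a_i[K_i]$. In a rational homology sphere there is exactly one such class.

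**Theorem B.** *Let $(L_n)$ be an admissible sequence of links with time scales $T_n$ and diffuse limit measures $\mu_1,\dots,\mu_m$. Put $\mu=\sum\mu_i$ and $\mu_a=\sum a_i\mu_i$.*

1. *If each $\mu_i$ is ergodic, then for every $a\in\mathbb R^m$,*
$$\lim_{n\to\infty}\frac{x_{L_n}(a)}{T_n^2}=\sum_{i}\Big|\sum_j a_j\,\mathrm{Lk}(\mu_i,\mu_j)\Big|.$$
2. *Without ergodicity, the right side is still a lower bound for the $\liminf$.*
3. *Without ergodicity, if $M$ is a rational homology sphere, the $\limsup$ is at most $\int|\mathrm{Lk}(\nu_p,\mu_a)|\,d\mu(p)$.*

For one orbit of a right-handed flow, the bounds (2) and (3) coincide. This recovers the theorem of [DR] for diffuse measures. Measures that give positive mass to a single orbit are not treated here.

For non-ergodic flows, a quantity larger than the absolute helicity does appear.

**Corollary C.** *Let $M$ be a rational homology sphere, and let $\mu$ be an invariant probability measure for which the fixed and periodic points form a null set. Choose $p_1,p_2,\dots$ independently with law $\mu$. Let $L(m,T)$ consist of the admissibly closed arcs $\phi^{[0,T]}p_i$, $i\le m$. Then almost surely*
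$$\lim_{m\to\infty}\lim_{T\to\infty}\frac{x_{L(m,T)}(1,\dots,1)}{(mT)^2}=\int|\mathrm{Lk}(\nu_p,\mu)|\,d\mu(p).$$

The right side exceeds $|\mathrm{Hel}(\mu)|$ exactly when $\mathrm{Lk}(\nu_p,\mu)$ takes both signs with positive probability. It is the analogue for closed manifolds of the "unsigned helicity" used in solar physics [YH].

**Proposition D.** *There are a smooth flow on $S^3$, a diffuse invariant probability measure $\mu$, and two sequences of periodic orbits equidistributing to $\mu$, with the following property. Along the first, $2g/T^2\to|\mathrm{Hel}(\mu)|=0$. Along the second, $2g/T^2\to\int|\mathrm{Lk}(\nu_p,\mu)|\,d\mu>0$.*

So ergodicity cannot be dropped from Theorem A, and both bounds in Theorem B are sharp.

### Method

For the upper bound we build a singular spanning surface out of $O(T)$ triangles. Its sheets approximate a vector potential $\alpha$, so it meets the link about $T^2\int|\alpha(X)|\,d\mu$ times. By a theorem of Gabai, self-intersections cost nothing. We may replace $\alpha$ by $\alpha+df$, and the ergodic theorem lets us make $\alpha(X)+Xf$ nearly constant.

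For the lower bound we prove a Bennequin inequality for the Thurston norm that has a separate absolute value for each component (Theorem 4.1). Its error term counts the corners of a rectangular diagram. We then show that long orbits need only $o(T^2)$ corners.

### Quoted results

**(G)** [Ga, Corollary 6.18]. In a compact oriented 3-manifold $E$, the Thurston norm equals the norm defined using arbitrary maps $(\Sigma,\partial\Sigma)\to(E,\partial E)$ of compact oriented surfaces.

**(B)** [Li]. If a knot $J\subset S^3$ is the closure of a braid with $s$ strands and exponent sum $e$, its Ozsváth–Szabó invariant satisfies $|2\tau(J)-e|\le s-1$.

**(HR)** Let $J_0,J_1$ be knots contained in balls of $M$. If they are cobordant in $M\times[0,1]$ by a smooth oriented surface $\Sigma$ of total genus $g$, then $|\tau(J_1)-\tau(J_0)|\le g$, where $\tau$ is computed in $S^3$.

This follows from Hedden and Raoux [HR, Theorem 1]. For $0\ne\xi\in\widehat{HF}(M,\mathfrak s)$, that theorem gives
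$$\langle c_1(\mathfrak s),[\Sigma]\rangle+[\Sigma]^2+2\tau_\xi(J_1)-2\tau_\xi(J_0)\le2g.$$
Here $[\Sigma]^2=0$, and $\tau_\xi(J_i)=\tau(J_i)$ by additivity under connected sum [HR, §2.2]. Average with the inequality for the conjugate of $\mathfrak s$, and then reverse the cobordism.

## 2. Linking of orbit arcs

Fix a Riemannian metric and a global orthonormal frame on $M$. Write $\ell$ for length and $\kappa$ for total curvature. Intersections are counted on parameter spaces, without signs. Constants written $C$ are independent of $n$ and of the small parameters $\delta,\eta,\rho$.

### Random translations

Using the frame, regard $v\in\mathbb R^3$ as a vector field, and let $\psi_v$ be its time-one map. For $y$ near $x$ there is a unique small $v(x,y)$ with $\psi_{v(x,y)}x=y$, and it depends smoothly on $(x,y)$.

Fix a small $\delta_0$. For $\delta\le\delta_0$, a *$\delta$-random vector* is one with a smooth rotation-invariant density supported in $\{|v|\le\delta\}$. For a Lipschitz surface $\sigma$ and a curve $\gamma$, the area formula for the map $v(\cdot,\cdot)$ on $\sigma\times\gamma$ gives
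$$\mathbb E\,\#(\psi_v\sigma\cap\gamma)=\mathbb E\,\#(\sigma\cap\psi_v\gamma)\le C_\delta\,\mathrm{area}(\sigma)\,\ell(\gamma).\tag{1}$$

### The blown-up square

Let $\widehat M$ be the compact manifold obtained from $M\times M$ by replacing the diagonal with its unit normal bundle. Give it a metric invariant under exchange of the factors. For curves $\gamma,\gamma'$, let $A(\gamma,\gamma')$ be the area in $\widehat M$ of $\gamma\times\gamma'$ minus the diagonal. Let $A_\delta(\gamma,\gamma')$ be the area of the part where $d(x,y)\le\delta$.

In a chart, let $e(s,t)$ be the unit vector pointing from $\gamma(s)$ to $\gamma'(t)$. The map $(x,y,e)$ embeds the blow-up. So the area element is comparable to
$$|\dot\gamma||\dot\gamma'|+|\dot\gamma||\partial_te|+|\dot\gamma'||\partial_se|+|\partial_se\times\partial_te|.\tag{2}$$
We call the last term the *Gauss term*. Its integral is a constant times the average number of crossings in a planar projection.

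There is a smooth 2-form $\omega$ on $\widehat M$ such that
$$\mathrm{lk}(K,K')=\int_{K\times K'}\omega\tag{3}$$
for disjoint rationally null-homologous closed curves. This is the usual propagator (compare [BC]). To construct it, take a cut-off angular form around the diagonal, and add a form from $M\times M$ so that $d\omega$ is a sum of products of closed forms on the two factors. Then (3) is Stokes' theorem on $S\times K'$, where $\partial S=K$.

Let $\mathbf n$ be a unit normal field along a rationally null-homologous $C^2$ knot $K$, and put $V(\mathbf n)=\int_K|\nabla\mathbf n|$. Let the push-off $K^{\mathbf n}$ approach $K$ in (3). The limiting surface is $K\times K$ together with a strip in $\partial\widehat M$. The strip is swept out by the half-circles that join the two unit tangents through $\mathbf n$. Bounding its area gives the standard Călugăreanu estimate
$$\Big|\mathrm{lk}(K,K^{\mathbf n})-\int_{K\times K}\omega\Big|\le C\big(\ell(K)+\kappa(K)+V(\mathbf n)\big).\tag{4}$$

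Suppose $\mathbf n$ is the normalized normal part of a uniformly random direction that is constant in the frame, or in a chart. Then $|\nabla\mathbf n|\le C(1+\text{curvature})/\sin\vartheta$, where $\vartheta$ is the angle between the direction and the tangent. Since $1/\sin\vartheta$ is integrable on $S^2$,
$$\mathbb E\,V(\mathbf n)\le C(\ell(K)+\kappa(K)).\tag{5}$$

The next lemma is classical. Estimates like Lemma 2.2 go back to Contreras and Iturriaga [CI].

**Lemma 2.1.** *The radial projection of an arc $\gamma\subset\mathbb R^3$ from any point has length at most $\pi+\kappa(\gamma)$.*

*Proof.* Let $e$ be the radial projection, $\mathbf t$ the unit tangent, and $\vartheta\in[0,\pi]$ the angle between them. The point $e$ moves along the great circle towards $\mathbf t$, so $\dot\vartheta\le|\dot{\mathbf t}|-|\dot e|$. Integrate. If the centre lies on $\gamma$, approximate it and use Fatou's lemma. ∎

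**Lemma 2.2.** *For all orbit arcs $\gamma,\gamma'$ of duration at most one, $A(\gamma,\gamma')\le C$.*

*Proof.* Cut the arcs into boundedly many short pieces. It suffices to treat two pieces in one convex chart. Let $X$ be $\lambda$-Lipschitz there, and parametrize by time.

Since $|\ddot\gamma|\le\lambda|\dot\gamma|$, each piece has total curvature at most $\lambda$. So Lemma 2.1 bounds the integrals of the middle terms of (2). Moreover,
$$|\partial_se+\partial_te|\le\frac{|X(y)-X(x)|}{|y-x|}\le\lambda.$$
Hence the Gauss term is at most $\lambda|\partial_te|$, and Lemma 2.1 applies again. ∎

Put
$$F_\delta=\{(x,y): \mathrm{dist}(\phi^{[0,1]}x,\phi^{[0,1]}y)\le\delta\}.$$
These sets are closed and decrease to $F_0$ as $\delta\to0$. If $\nu'$ is diffuse, then $(\nu\times\nu')(F_0)=0$ by Fubini's theorem.

For $x\ne y$, let $k(x,y)$ be the area in $\widehat M$ spanned by $(X(x),0)$ and $(0,X(y))$. For invariant measures $\nu,\nu'$, average over unit time in both variables and use Lemma 2.2. This gives, for every $\delta>0$,
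$$\iint_{0<d(x,y)\le\delta}k\,d\nu\,d\nu'\le C\,(\nu\times\nu')(F_\delta).\tag{6}$$
Therefore the integral
$$\mathrm{Lk}(\nu,\nu')=\iint_{x\neq y}\omega\big((X(x),0),(0,X(y))\big)\,d\nu(x)\,d\nu'(y)$$
converges absolutely and is bounded on probability measures. By (6), it is also weak-$*$ continuous at pairs of diffuse measures.

### Admissible sequences

**Definition 2.3.** Let $T_n\to\infty$. Let $L_n=K_{n,1}\cup\dots\cup K_{n,m}$ be $C^2$ links whose components vanish in $H_1(M;\mathbb R)$. Suppose $K_{n,i}$ consists of an orbit arc $\phi^{[0,T_{n,i}]}p_{n,i}$ and a possibly empty closing arc, and that
$$\frac1{T_n}\int_0^{T_{n,i}}\delta_{\phi^tp_{n,i}}\,dt\longrightarrow\mu_i$$
for finite measures $\mu_i$. The sequence is *admissible* if the union $\Gamma_n$ of the closing arcs satisfies
$$\ell(\Gamma_n)=o(T_n),\qquad\kappa(\Gamma_n)=O(T_n),\qquad A(\Gamma_n,L_n)=o(T_n^2).$$

In $\mathbb R^3$, the last condition says that an average projection has $o(T_n^2)$ crossings on the closing arcs. We often omit the index $n$. Note that $\ell(L)+\kappa(L)=O(T)$.

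The *linking matrix* $\Lambda$ of a framed link has entries $\Lambda_{ij}=\mathrm{lk}(K_i^{\mathbf n},K_j)$.

**Lemma 2.4.** *For an admissible sequence,*
$$\limsup T^{-2}A_\delta(K_i,K_j)\le C\,(\mu_i\times\mu_j)(F_\delta).\tag{7}$$
*If $(\mu_i\times\mu_j)(F_0)=0$ and the framings satisfy $V(\mathbf n)=o(T^2)$, then $T^{-2}\Lambda_{ij}\to\mathrm{Lk}(\mu_i,\mu_j)$.*

*Proof.* The closing arcs contribute $o(T^2)$ to all the integrals involved. Average the remaining area over unit squares in the two time variables. By Lemma 2.2, a square contributes at most $C$. It contributes nothing unless its initial pair of points lies in $F_\delta$. Since $F_\delta$ is closed, weak convergence gives (7).

Next, split $\omega$ using a cut-off function supported within distance $\delta$ of the diagonal. Weak convergence applies to the part away from the diagonal. The other part is small by (6) and (7). Thus $T^{-2}\int_{K_i\times K_j}\omega\to\mathrm{Lk}(\mu_i,\mu_j)$. Now use (3) and (4). ∎

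In the setting of Theorem B we write $\varepsilon(\delta)=(\mu\times\mu)(F_\delta)$. It tends to $0$ with $\delta$.

**Lemma 2.5.**

*(a) Suppose disjoint embedded orbit arcs have limit measures $\mu_i$ with zero asymptotic cycle, meaning that $\int\theta(X)\,d\mu_i=0$ for all closed 1-forms $\theta$. Then they can be closed admissibly into null-homologous knots.*

*(b) Let $m=1$, and let the orbit arcs lie in a compact set $B$. Take the closing arcs from a $C^2$-compact family of embedded arcs whose tangents are linearly independent of $X$ at points of $B$. Then $A(\Gamma,L)=O(T)$.*

*(c) Let $M$ be a rational homology sphere. Suppose $X$ has finitely many zeros and is ergodic for a volume. Then, for almost every $p$, closing $\phi^{[0,T]}p$ by a shortest geodesic is admissible along a set of times of density one. The geodesic is perturbed slightly if it meets the orbit arc.*

*Proof.* Corners are rounded at a sufficiently small scale. The Gauss term is scale invariant, so rounding adds $O(1)$ to its integral per corner. By Lemma 2.1, the other terms of (2) contribute $O(T)$ for each closing piece of bounded length and total curvature. So only the Gauss term needs attention.

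(a) By the hypothesis, each orbit arc can be closed null-homologously by a broken line of $o(T)$ short coordinate segments in a fixed finite atlas. Choose its vertices successively at random in balls of a fixed small radius.

Consider a segment issuing from a given point $y$ in a random direction $w$, and a curve $\gamma$ already constructed. Integrating the Gauss term along the whole line gives $2|\dot\theta_w|$, where $\theta_w$ is the angle of $\gamma(t)$ around that line. If $e$ is the radial projection of $\gamma$ from $y$, then $|\dot\theta_w|\le|\dot e|/\sin\angle(e,w)$. By Lemma 2.1, the expected contribution of all previous curves is $O(T)$.

So we can choose each vertex so that the new segment contributes $O(T)$ and creates no intersection or cusp. By Markov's inequality, the last vertex can be chosen to work for both adjacent segments. We take those two segments in one chart. They are coplanar, so their mutual Gauss term vanishes. The total is $o(T)\cdot O(T)$.

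(b) By compactness, $A(\Gamma,\Gamma)$ is bounded. Consider short nearby pieces $\gamma$ of the closing arc and $\gamma'$ of the orbit. Their tangents are uniformly independent. Hence the points $w=\gamma'(t)-\gamma(s)$ form part of a graph over a plane with uniformly bounded first and second derivatives. The Gauss integral is $\int|\langle w,N\rangle|\,|w|^{-3}$ over this part, where $N$ is the unit normal.

Let $w_0$ be a point of the whole graph nearest to $0$. Put $d=|w_0|$ and $r=|w-w_0|$. Then $|\langle w,N\rangle|\le d+Cr^2$ and $|w|\ge\max(d,r/2)$. So the integral is bounded independently of $d$. There are $O(T)$ pairs of pieces.

(c) Call $(p,q)$ good if $q\ne p$ is outside the cut locus of $p$, and the shortest geodesic from $p$ to $q$ has tangent everywhere independent of $X$. Good pairs form an open set. This set has full measure, because pairs on a geodesic that is tangent to $X$ somewhere, or passes through a zero, depend on at most five parameters.

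For almost every $p$, the orbit equidistributes and the good $q$ have full measure. Apply (b) to compact sets exhausting the good $q$. It follows that the times with $A(\Gamma,L)\le T^{3/2}$ have density one. ∎

## 3. The upper bound

Let $c=\sum c_\sigma\sigma$ be a real Lipschitz singular 2-chain. Put
$$\|c\|=\sum|c_\sigma|,\qquad\mathrm{area}(c)=\sum|c_\sigma|\,\mathrm{area}(\sigma),\qquad I(c)=\sum|c_\sigma|\,\#\sigma^{-1}(L).$$

**Lemma 3.1.** *Suppose the edges of $c$ miss $L$. Suppose also that $\partial c$ lies in a tubular neighbourhood of $L$ and is homologous there to $\sum a_iK_i$. Then $x_L(a)\le2\|c\|+I(c)$.*

*Proof.* We may assume that $I(c)$ is finite. The condition that $\partial c$ lie in the neighbourhood is a rational linear condition on the coefficients, and $a$ depends linearly on them. By continuity and homogeneity, we may assume that the coefficients are integers.

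Glue the $\|c\|$ triangles in pairs along cancelling edges. This gives a compact oriented surface. Remove a small disc around each preimage of $L$. The resulting surface has $\chi_-\le2\|c\|+I(c)$, where $\chi_-$ is the sum of $\max(0,-\chi)$ over the components. Retract it to $(E,\partial E)$ and apply (G). ∎

The next lemma is a version of the Federer–Fleming deformation theorem that also counts triangles. For a finite real combination $Y=\sum y_r\gamma_r$ of closed $C^1$ curves, put $\ell(Y)=\sum|y_r|\ell(\gamma_r)$.

**Lemma 3.2.** *For each small $\rho>0$ there are a constant $C_\rho$ and finitely many smooth 1-forms $\theta_j$ with the following property. Every null-homologous $Y$, after subdivision, bounds a chain $R$ with*
$$\mathrm{area}(R)\le C\rho\,\ell(Y)+C_\rho\sum_j\Big|\int_Y\theta_j\Big|,\qquad\|R\|\le C_\rho\Big(\ell(Y)+\sum|y_r|\Big).$$

*Proof.* Take a partition of unity $(\chi_q)$ indexed by a maximal $\rho$-separated set, with $\chi_q$ supported in $B(q,2\rho)$ and $|d\chi_q|\le C/\rho$. The supports have bounded overlap. Using short geodesic segments, put
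$$P\gamma=\sum_{q,q'}\Big(\int_\gamma\chi_q\,d\chi_{q'}\Big)[q,q'],\qquad Hx=\sum_q\chi_q(x)[x,q].$$

Let $\gamma$ be an arc from $x$ to $y$ of length at most $\rho$. Then $\gamma-P\gamma+Hy-Hx$ is a cycle in a ball of radius $C\rho$, and its coefficients have bounded absolute sum. Coning fills it with norm at most $C$ and area at most $C\rho^2$. If $\gamma$ is closed, the $H$ terms cancel and the area is at most $C\rho\,\ell(\gamma)$.

Cut each $\gamma_r$ longer than $\rho$ into arcs of length between $\rho/2$ and $\rho$, and add up the fillings. The $H$ terms cancel, so we have filled $Y-PY$ with area at most $C\rho\,\ell(Y)$.

Finally, $PY$ lies in the finite-dimensional space of null-homologous cycles made of the segments $[q,q']$. Fill it using a fixed linear right inverse of $\partial$ on that space. Take the $\theta_j$ to be the forms $\chi_q\,d\chi_{q'}$. ∎

### Smoothing

Let $v$ be $\delta$-random. The annulus $\{\psi_{sv}K_j:0<s\le1\}$ meets $K_i$ only at pairs $(x,y)$ with $d(x,y)\le\delta$ for which $v(x,y)$ has the direction of $v$. The direction of $v(x,y)$ is a smooth map to $S^2$ near $\partial\widehat M$. So the area formula gives
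$$\mathbb E\,\#\big(\{\psi_{sv}K_j:0<s\le1\}\cap K_i\big)\le C\,A_\delta(K_i,K_j).\tag{8}$$

An invariant measure $\nu$ defines a closed 1-current $\theta\mapsto\int\theta(X)\,d\nu$. If $Z$ is such a current or a closed curve, then $\mathbb E\,\psi_vZ$ has the form $\theta\mapsto\int\beta_Z\wedge\theta$ for a smooth closed 2-form $\beta_Z$. Indeed, the change of variable $y=\psi_vx$ shows that $Z\mapsto\beta_Z$ has a smooth kernel.

Put $\alpha_Z=d^*\mathcal G\beta_Z$, where $\mathcal G$ is the Green operator of the Hodge Laplacian. If $Z$ is null-homologous, then $d\alpha_Z=\beta_Z$. Define
$$\mathrm{Lk}_\delta(\nu,\nu')=\int\alpha_{\nu'}(X)\,d\nu.$$
This bilinear form has a continuous kernel on $M\times M$.

**Lemma 3.3.** *The inequality*
$$|\mathrm{Lk}_\delta(\nu,\nu')-\mathrm{Lk}(\nu,\nu')|\le C\,(\nu\times\nu')(F_\delta)$$
*holds for the pairs $(\mu_i,\mu_j)$ of Theorem B. On a rational homology sphere, it holds for all invariant $\nu,\nu'$ with $(\nu\times\nu')(F_0)=0$.*

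*Proof.* By Stokes' theorem, $\mathbb E\,\mathrm{lk}(K_i,\psi_vK_j)=\int_{K_i}\alpha_{K_j}$. After division by $T^2$, this tends to $\mathrm{Lk}_\delta(\mu_i,\mu_j)$.

By (8), it differs from $\mathbb E\lim_{s\to0^+}\mathrm{lk}(K_i,\psi_{sv}K_j)$ by at most $CA_\delta(K_i,K_j)$. By (3)–(5), the latter expectation is $\int_{K_i\times K_j}\omega+O(T)$. The first claim now follows from Lemma 2.4 and its proof.

For the second claim, ergodic decomposition reduces us to ergodic $\nu,\nu'$ that are not carried by one and the same orbit. The case of a zero of $X$ is trivial. Otherwise, choose generic points on different orbits and close their arcs as in Lemma 2.5(a). The argument above for $i\ne j$ applies. It needs the two curves to be disjoint, but not embedded, so periodic orbits are allowed. ∎

**Proposition 3.4.** *In the setting of Theorem B, fix $a$ and $\delta$, and put $\alpha=\alpha_{\mu_a}$. For every smooth function $f$,*
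$$\limsup\frac{x_L(a)}{T^2}\le\int|\alpha(X)+Xf|\,d\mu+C|a|_\infty\,\varepsilon(\delta).$$

*Proof.* Put $Z=\sum a_iK_i$ and $\alpha'=\alpha+df$, and fix $\epsilon>0$.

*Step 1: write $\alpha'$ as an average of surfaces.* Around any point, choose coordinates in which $X$ at that point is a multiple of the first coordinate vector. Use small charts of this kind and a partition of unity. We obtain a finite sum $\alpha'=\sum_r g_r\,dy_r$ with
$$\sum_r|g_r\,dy_r(X)|\le|\alpha'(X)|+\epsilon.\tag{9}$$
Here $y_r$ is a coordinate function, and $g_r$ is smooth and compactly supported in its chart.

For $t\neq0$, let $S_{r,s,t}=\{y_r=s,\ g_r/t\ge1\}$, cooriented by $\mathrm{sign}(t)\,dy_r$. For almost all $(s,t)$ this is a compact smooth surface with boundary. It is empty outside a bounded parameter set $\Omega$, which we equip with Lebesgue measure. For every 2-form $\beta$ and curve $\gamma$, Fubini's theorem and the coarea formula give
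$$\int_\Omega\int_S\beta=\int_M\alpha'\wedge\beta,\qquad\int_\Omega\ell(\partial S)<\infty,\qquad\int_\Omega\#(S\cap\gamma)=\sum_r\int_\gamma|g_r\,dy_r|.\tag{10}$$

*Step 2: sample.* Choose independently $\delta$-random vectors $v_1,\dots,v_k$ and surfaces $S_1,\dots,S_k$ with parameters uniform in $\Omega$. These samples do not depend on $n$. Put
$$Q=\frac{|\Omega|}k\sum_lS_l,\qquad Y=\frac1{kT}\sum_l\psi_{v_l}Z-\partial Q.$$
The cycle $Y$ is null-homologous, and $\mathbb E\,\ell(Y)$ is bounded independently of $n$ and $k$.

For each smooth 1-form $\theta$, (10) gives
$$\mathbb E\int_Y\theta=\int(\beta_{Z/T}-d\alpha)\wedge\theta\longrightarrow0.$$
The variables $T^{-1}\int_{\psi_{v_l}Z}\theta$ are uniformly bounded. The variables $\int_{\partial S_l}\theta$ are integrable and do not depend on $n$. So the law of large numbers gives
$$\lim_{k\to\infty}\limsup_{n\to\infty}\mathbb E\Big|\int_Y\theta\Big|=0.\tag{11}$$
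Let $R$ be the filling of $Y$ given by Lemma 3.2 at scale $\rho$.

*Step 3: assemble a spanning chain.* Let $u$ be an independent $\eta$-random vector. For each $l$, join a tiny push-off of $Z$ in the direction $v_l$ to $\psi_u\psi_{v_l}Z$, using the annuli $\psi_{sv_l}Z$ followed by the annuli $\psi_{su}\psi_{v_l}Z$. Let $W$ be the average over $l$ of these chains. With the appropriate orientation, the boundary of
$$c=W+T\,\psi_u(R+Q)$$
is the average of the push-offs.

Almost surely, we can triangulate $c$ with edges missing $L$. For fixed samples and fixed $\rho$, we have $\|c\|=O(T)$, uniformly in $u$. So Lemma 3.1 gives $x_L(a)\le I(c)+O(T)$.

*Step 4: count intersections.* Let $C'$ denote constants independent of $n,k,\rho,\eta$.

The first annuli in $W$ are controlled by (8). An intersection of one of the second annuli with $L$ is an intersection of $\psi_{v_l}L$ with the surface $\{\psi_{-su}L:0\le s\le1\}$. That surface has area at most $C\eta T$. So (1) and (7) give
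$$\limsup T^{-2}\,\mathbb E\,I(W)\le C|a|_\infty\varepsilon(\delta)+C'\eta.$$
Applying (10) to $\psi_{-u}L$ and using (9) gives
$$\limsup T^{-1}\,\mathbb E\,I(\psi_uQ)\le\int|\alpha'(X)|\,d\mu+\epsilon\,\mu(M)+C'\eta.$$
Averaging over $u$ alone, (1) and Lemma 3.2 give
$$T^{-1}\,\mathbb E_uI(\psi_uR)\le C_\eta\Big(\rho\,\ell(Y)+C_\rho\sum_j\Big|\int_Y\theta_j\Big|\Big).$$

Pass to a subsequence realizing $\limsup x_L(a)/T^2$. Average the inequality of Step 3 over $u$, and then apply Fatou's lemma over the samples. This bounds the $\limsup$ by the sum of the three limiting expectations. Now let $k\to\infty$, using (11). Then let $\rho\to0$, $\eta\to0$ and $\epsilon\to0$, in this order. ∎

**Proof of the upper bounds in Theorem B.** Put $h=\alpha(X)$ and
$$f_S=\frac1S\int_0^S\!\!\int_0^sh\circ\phi^t\,dt\,ds,\qquad\text{so that}\qquad h+Xf_S=\frac1S\int_0^Sh\circ\phi^s\,ds.$$
The function $f_S$ is $C^1$, so Proposition 3.4 applies to it by approximation. Let $S\to\infty$. Birkhoff's theorem gives
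$$\limsup\frac{x_L(a)}{T^2}\le\int|\mathrm{Lk}_\delta(\nu_p,\mu_a)|\,d\mu(p)+C|a|_\infty\varepsilon(\delta).$$

If the $\mu_i$ are ergodic, the integral equals $\sum_i|\mathrm{Lk}_\delta(\mu_i,\mu_a)|$. In this case, and also when $M$ is a rational homology sphere, Lemma 3.3 lets us replace $\mathrm{Lk}_\delta$ by $\mathrm{Lk}$ with error at most $C|a|_\infty\varepsilon(\delta)$. Let $\delta\to0$. This proves part (3) and the upper bound in part (1). ∎

## 4. A Bennequin inequality for the Thurston norm

A *rectangular diagram* consists of north–south and east–west segments, with the north–south segment on top at each crossing. We use the following standard fact [Cr; NT].

**(R)** A planar rectangular link diagram with $k$ corners and writhe $w$ represents the closure of a braid with $O(k)$ strands and exponent sum $w+O(k)$.

The braid is obtained by throwing each southward segment around the braid axis. Each throw changes the blackboard framing by a bounded amount.

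A *scaffold* is an oriented surface $G\subset M$ made of finitely many squares joined by bands. A framed link is *carried by $G$ with data $(N,c)$* if it has a blackboard-framed diagram on $G$ of the following form.

* Each band contains at most $N$ parallel strands, with arbitrary orientations.
* Each square contains a rectangular tangle diagram, and these diagrams have at most $c$ corners in total.

**Theorem 4.1.** *There are an absolute constant $C_0$ and, for each scaffold $G$, a constant $C_G$ with the following property. Let $L$ be a framed link with rationally null-homologous components and linking matrix $\Lambda$. If $G$ carries $L$ with data $(N,c)$, then*
$$x_L(a)\ge\sum_i|(\Lambda a)_i|-|a|_\infty\,(C_0c+C_GN)\qquad\text{for all }a\in\mathbb R^m.$$

Dasbach and Mangum [DM] applied Bennequin's inequality to the boundary of a norm-minimizing surface. To obtain the separate absolute values, we instead view that surface as a cobordism between two parts of its boundary.

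*Proof.* By continuity and homogeneity, it suffices to bound the norm of an integral class with boundary $\sum a_iK_i$, where each $a_i\ne0$ and each $a_iK_i$ vanishes in $H_1(M;\mathbb Z)$. After reorienting components, we may assume $a_i>0$.

Put $b=\Lambda a$ and $k=|a|_\infty(c+C_G'N)$, with $C'_G$ sufficiently large. All constants in $O(k)$ below are absolute.

*Step 1: a cobordism.* Take a norm-minimizing surface $S$. Cap off inessential boundary curves, join adjacent oppositely oriented boundary curves by annuli, and discard closed components. None of this increases $\chi_-(S)$.

The surface has intersection number $a_i$ with the meridian of $K_i$, and $b_i$ with its framed longitude. So its boundary near $K_i$ is the cable $C_i$ of class
$$a_i\cdot\text{longitude}-b_i\cdot\text{meridian}.$$
Thus $C_i$ consists of $a_i$ framed parallels of $K_i$, with the braid $(\sigma_1\cdots\sigma_{a_i-1})^{-b_i}$ inserted.

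Let $I_+=\{i:b_i\ge0\}$, let $I_-$ be its complement, and put $C_\pm=\bigcup_{i\in I_\pm}C_i$. Take a function $S\to[0,1]$ that equals $1$ exactly on $C_+$, equals $0$ exactly on $C_-$, and is regular there. Its graph is a cobordism in $M\times[0,1]$ from the reverse of $C_-$ to $C_+$.

*Step 2: remove the twisting.* Using $a_i$ saddles, split off the closure of each inserted braid into a small ball. What remains of $C_\pm$ is a null-homologous framed link $P_\pm$ of parallel copies. Its total self-linking number is
$$w_\pm=\sum_{i,j\in I_\pm}a_ia_j\Lambda_{ij}.$$

*Step 3: move $P_\pm$ into a ball.* Fix a Heegaard handlebody $H=F\times[0,1]\subset M$. Here $F$ is a rectangle with holes, and it is cut into a disc by east–west slits. Isotope $G$ into the interior of $H$.

Add to $G$ annuli close to $\partial H$ and parallel to it, following the attaching curves $\zeta_j$ of the other handlebody. Isotope the enlarged surface in $H$, once and for all, so that it lies flat over $F$ as follows.

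* The squares project away from the slits and from the rest of the surface.
* The bands and annuli follow rectangular paths, with north–south over east–west at crossings.

Twists of bands are realized by curls, and a crossing of the wrong type is corrected by rotating it locally.

Now $P_\pm$ has a rectangular diagram on $F$ with $O(k)$ corners. The number of times it meets the slits is at most $|a|_\infty N$ times a constant depending on $G$. Its class in $H_1(H;\mathbb Z)$ lies in the subgroup generated by the $\zeta_j$. So we can cancel this class by adding parallel copies of the $\zeta_j$ in the annuli. The result still has $O(k)$ corners and $O(k)$ intersections with the slits. The added curves bound disjoint discs in $M\setminus P_\pm$, so they are births of zero-framed unknots.

Each slit now has algebraic intersection number zero with the diagram. Perform planar saddles on adjacent oppositely oriented strands until the diagram misses all the slits. This takes $O(k)$ saddles and adds $O(k)$ corners. The link now lies in a ball. The births and planar saddles preserve total self-linking, so its planar rectangular diagram has writhe $w_\pm$.

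*Step 4: compare the two ends.* Apply (R), and include the braids split off in Step 2. With $O(k)$ further saddles, each adding one braid generator, join all components into a knot $J_\pm$. If $I_\pm$ is empty, create an unknot by a birth.

Thus $C_\pm$ is cobordant, by $O(k)$ births and saddles, to a knot $J_\pm$ in a ball. This knot is the closure of a braid with $O(k)$ strands and exponent sum
$$e_\pm=w_\pm-\sum_{i\in I_\pm}(a_i-1)b_i+O(k).$$

Put $w_0=\sum_{i\in I_+,\,j\in I_-}a_ia_j\Lambda_{ij}$. Since $\Lambda$ is symmetric, $\sum_{i\in I_\pm}a_ib_i=w_\pm+w_0$ for both signs. Hence
$$e_\pm=\sum_{i\in I_\pm}b_i-w_0+O(k),\qquad e_+-e_-=\sum_i|b_i|+O(k).$$

Stack the three cobordisms. The result has $O(k)$ components and Euler characteristic at least $-\chi_-(S)-O(k)$. So its total genus satisfies $2g\le\chi_-(S)+O(k)$. The invariant $\tau$ does not depend on the orientation of the knot. Therefore (B) and (HR) give
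$$\sum_i|b_i|\le2|\tau(J_+)-\tau(J_-)|+O(k)\le\chi_-(S)+O(k).\qquad∎$$

## 5. The lower bound

The next lemma shows that only crossings between nearby strands contribute substantially to the number of corners.

**Lemma 5.1.** *Fix a smooth triangulation of $M$. On each tetrahedron $\Delta$, fix positively oriented affine coordinates $(x,y,z)$ in which no face is parallel to the $z$-axis. There are a scaffold $G$ and a constant $C_1$, depending only on these choices, with the following property.*

*Let $L$ be a link that misses the edges and meets the faces transversally in $N$ points. Suppose the projections of the tangles $L\cap\Delta$ to the $(x,y)$-plane are generic, with $c$ crossings and $b$ critical points of $y$ in total. Frame $L$ by $\partial_z$ in each tetrahedron, turning by at most $\pi$ at each face. Then, after an isotopy, $G$ carries $L$ with data $(N,\ 2(c+b)+C_1N)$.*

*Proof.* We begin with two observations about braids.

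(i) Call a braid *simple* if any two strands cross at most once and all crossings have the same sign. A simple braid on $s$ strands has a rectangular diagram with $O(s)$ corners. To draw it, let the $i$-th strand come from the east to the point $(\pi(i),i)$ and turn north, for a suitable permutation $\pi$. Exchanging east and west gives the other sign.

(ii) *Combing* a finite planar set in a generic direction means pulling its points out along parallel rays, so that they form a flat band. Rotating the direction by at most $\pi$ changes the result by a simple braid. Indeed, each pair of points lines up with the direction at most once, and always with the same crossing sign.

A *slide* is a collision-free motion in which all points move parallel to one direction. After a small perturbation, a slide has no effect on the combing in that direction. Consequently, performing $r$ slides and then combing in one direction differs from combing at once in another direction by at most $r+1$ simple braids.

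*Step 1: line up the points on each face.* On each face $f$, choose a side and the median to that side. Let $I_f$ be the middle third of the median. By an isotopy supported near $f$, slide the points of $L\cap f$ parallel to the chosen side onto the median, and then along the median into $I_f$.

These motions are slides in the coordinates of both adjacent tetrahedra. So each $\Delta$ now contains its original tangle, with boundedly many slides of the endpoints appended.

*Step 2: redraw the original tangle in $\Delta$.* The upper faces of $\Delta$ together project injectively to the plane, and so do the lower faces. Extend the ends of the tangle in the $z$-direction. We may then view it in a slab $\mathbb R^2\times[-1,1]$, with the same diagram and with its endpoints on the top and bottom planes.

Redraw the diagram from south to north, keeping the $y$-levels of its crossings, critical points and endpoints. Draw the strands north–south between these levels, and treat the special levels as follows.

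* At a crossing, keep the upper strand straight and move the lower strand past it by one east–west segment.
* At a maximum or minimum, use one east–west segment.
* At a top endpoint, end with a short east–west segment. Choose it so that no north–south segment and no other top endpoint has the same $x$-coordinate as this endpoint.

New strands can always be inserted between existing ones, so no other strand has to move. The new diagram has $2(c_\Delta+b_\Delta)+O(N_\Delta)$ corners, where the subscripts denote the counts in $\Delta$. It differs from the old diagram by a planar isotopy that moves the endpoints only east–west. This is one more slide.

*Step 3: comb.* The segments $I_f$ in the top plane are fixed and disjoint. A fixed finite sequence of slides, which shrinks, shears and translates them, puts them on one line. From there they leave the slab as flat bands lying side by side.

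In total, the top endpoints undergo boundedly many slides. By (ii), we may instead comb the top endpoints of the redrawn diagram directly northwards, and append boundedly many simple braids. In the same way, comb the bottom endpoints westwards.

The northward rays pass over everything, and the westward rays pass under everything. So the diagram remains rectangular. By (i), the appended braids add $O(N_\Delta)$ corners.

Each $\Delta$ now contains a rectangular tangle in a square, joined by four bands to the segments $I_f$. Up to isotopy, these squares and bands do not depend on $L$. They form $G$. We add half-twists to the bands where needed to orient $G$, and compensate each one by a simple braid.

*Step 4: the framing.* The planar isotopy preserves the blackboard framing. Each endpoint undergoes boundedly many slides and changes of direction. So the prescribed framing differs from the blackboard framing on $G$ by boundedly many twists per endpoint. Each twist is corrected by a curl with boundedly many corners. ∎

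**Proof of Theorem B(2).** Pass to a subsequence realizing $\liminf x_L(a)/T^2$. Fix a smooth triangulation, with affine coordinates on its tetrahedra.

Given $\delta>0$, subdivide linearly until all tetrahedra have diameter less than $\delta$, even after applying any $\psi_v$ with $|v|\le\delta_0$. The small tetrahedra inherit the original coordinates. Move the triangulation by $\psi_v$, where $v$ is $\delta_0$-random, and rotate all coordinates by a uniformly random element of $SO(3)$.

Almost surely, Lemma 5.1 applies to every $L_n$, after an arbitrarily small perturbation that does not change the counts. Let $\mathbf n$ be the framing in that lemma. We have the following estimates.

* $\mathbb E\,N=O(T)$, by (1).
* $\mathbb E\,b=O(T)$, by Crofton's formula for the tangent indicatrix and the bound on total curvature.
* $\mathbb E\,V(\mathbf n)=O(T)$, by (5) and the bound on $N$.
* $\mathbb E\,c\le C\,A_\delta(L,L)$, by (2).

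The last constant does not depend on $\delta$, because the charts range over a fixed compact family.

Apply Fatou's lemma to $c/T^2+(N+b+V(\mathbf n))/T^{3/2}$, and use (7). We obtain one translation, one rotation and a further subsequence along which
$$c\le(C\varepsilon(\delta)+\delta)\,T^2,\qquad N+b+V(\mathbf n)=O(T^{3/2}).$$

The scaffold is now fixed, and Lemma 2.4 gives $T^{-2}\Lambda_{ij}\to\mathrm{Lk}(\mu_i,\mu_j)$. So Lemma 5.1 and Theorem 4.1 yield
$$\liminf\frac{x_L(a)}{T^2}\ge\sum_i|\mathrm{Lk}(\mu_i,\mu_a)|-2C_0|a|_\infty\,(C\varepsilon(\delta)+\delta).$$
Let $\delta\to0$. Together with §3, this completes the proof of Theorem B. ∎

## 6. Proofs of the remaining statements

**Proof of Theorem A.** We claim that a null-homologous knot $K$ satisfies
$$x_K(1)\le2g(K)\le x_K(1)+C(1+\ell(K)).$$
The first inequality is immediate.

For the second, any real class with boundary $[K]$ differs from an integral class with boundary $[K]$ by a bounded combination of fixed closed surfaces generating $H_2(M)$. By (1), these surfaces can be moved so that they meet $K$ at most $C\ell(K)$ times. The combination therefore has norm at most $C(1+\ell(K))$. A norm-minimizing surface for the integral class can be given a single boundary curve, as in Step 1 of Theorem 4.1. It then gives a Seifert surface with $2g-1$ at most the norm of that class. This proves the claim.

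Now apply Theorem B(1) with $m=1$. For the last assertion, almost every point $p$ that is neither fixed nor periodic is generic for a diffuse ergodic measure $\nu_p$. Admissible closings exist by Lemma 2.5(a). ∎

**Proof of Corollary C.** Almost surely, the $p_i$ lie on distinct orbits and are generic for diffuse ergodic measures. By Theorem B(1), the inner limit is
$$\frac1m\sum_{i\le m}\Big|\frac1m\sum_{j\le m}\mathrm{Lk}(\nu_{p_i},\nu_{p_j})\Big|.$$
The terms are uniformly bounded, by (6). Hoeffding's inequality and the Borel–Cantelli lemma show that, almost surely, the inner averages differ from $\mathrm{Lk}(\nu_{p_i},\mu)$ by $o(1)$, uniformly in $i\le m$. The strong law of large numbers finishes the proof. ∎

**Proof of Proposition D.** Place a Lorenz template, with all crossings positive, on one side of a plane $\Pi\subset\mathbb R^3$. Place its mirror image on the other side. Join the two templates by one strip in each direction, each crossing $\Pi$ once transversally.

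Thicken the resulting template in the standard way [GHS], and extend the vector field to $S^3$. This gives a smooth flow with a transitive hyperbolic basic set $B$. It contains two mirror-image suspended horseshoes $B_\pm$.

Let $\mu_+$ be a fully supported ergodic probability measure on $B_+$, and let $\mu_-$ be its mirror image. Two generic arcs of duration $T$ on the Lorenz template cross at least a positive constant times $T^2$ times, always positively. So $h=\mathrm{Hel}(\mu_+)>0$. Also $\mathrm{Hel}(\mu_-)=-h$ and $\mathrm{Lk}(\mu_+,\mu_-)=0$. For $\mu=\frac12(\mu_++\mu_-)$, it follows that
$$\mathrm{Hel}(\mu)=0,\qquad\int|\mathrm{Lk}(\nu_p,\mu)|\,d\mu=\frac h2.$$

*First sequence.* Periodic measures and diffuse ergodic measures are both dense among the invariant probability measures on $B$ [Si]. Take diffuse ergodic measures $\mu^{(k)}\to\mu$. By continuity, $\mathrm{Hel}(\mu^{(k)})\to0$.

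By Theorem A, there is a periodic orbit $K_k$ of period $T_k\ge k$ whose measure is within $1/k$ of $\mu^{(k)}$ and which satisfies
$$2g(K_k)/T_k^2\le|\mathrm{Hel}(\mu^{(k)})|+1/k.$$
These orbits equidistribute to $\mu$, and $2g(K_k)/T_k^2\to0$.

*Second sequence.* Take the periodic orbit that follows the itinerary of a $\mu_+$-generic point for time $T/2+O(1)$, crosses $\Pi$, follows the mirror itinerary for the same time, and crosses back. These orbits also equidistribute to $\mu$.

Each of them meets $\Pi$ in exactly two points. So it is a connected sum of two knots, each an orbit arc closed by a segment in $\Pi$. Since $X$ is transverse to $\Pi$ along $B$, these closings are admissible by Lemma 2.5(b). Theorem A and the additivity of the genus give
$$2g=2h\,(T/2)^2+o(T^2).$$
Hence $2g/T^2\to h/2$. ∎
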